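\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\S{\mathbb{S}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\les{\lesssim}
\newcommand\bv{\mathbf{v}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\gf{\mathfrak{g}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
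\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger maps near the ground state]{Soliton resolution near the ground state for Schr\"odinger maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger maps from $\R^{2+1}$ into $\S^2$ near harmonic maps, with no symmetry or spatial localization assumed, and with smallness measured only in the energy norm. For every smooth solution of degree one whose energy is slightly above the ground state energy, we prove dispersive bounds which are uniform up to the maximal time of existence. From these we deduce soliton resolution, continuously in time. At a finite blow-up time, exactly one ground state concentrates at one point, faster than the self-similar rate, and no other energy is lost. A global solution decouples into a modulated ground state and a free wave written in a moving frame. Corresponding results hold near a harmonic map of arbitrary degree, for solutions which stay close to its symmetry orbit.
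\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The object of this article is the Schr\"odinger map flow
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0,
\end{equation}
for maps from $\R^{2+1}$ into the unit sphere $\S^2\subset\R^3$. Its Hamiltonian
\[
E(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx
\]
is conserved. It is also unchanged by the symmetry $u(t,x)\to u(t/\lambda^2,x/\lambda)$, which makes the problem \emph{energy critical}.

We call a solution \emph{smooth} if $\nabla u\in C_tH^k$ for every $k\geq0$. Data of this regularity generate a unique maximal smooth solution, which can be continued as long as these norms remain bounded \cite{SSB,DW,McG}. Solutions of small energy are global by the theorem of Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. For conditional results at larger energy, and for data which are small in a Besov norm, see \cite{Sm,DS,DM}. Much less is known about general large solutions. It was recently shown that scattering may fail even below the energy of the first harmonic map \cite{Wei,CH}.

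\subsection{Homotopy classes and the ground state}
A finite energy map has an integer degree
\[
m=\frac1{4\pi}\int_{\R^2}b\,dx,\qquad b=u\cdot(\partial_1u\times\partial_2u).
\]
A reflection in $x$ preserves \eqref{SM} and changes the sign of $m$, so we only discuss $m\geq1$. In terms of the tangent vector field
\[
W=W[u]=\partial_1u+u\times\partial_2u
\]
we have Bogomolny's identity
\begin{equation}\label{bog}
E(u)=4\pi m+\tfrac12\|W\|_{L^2}^2 .
\end{equation}
The finite energy harmonic maps of degree $m$ are the solutions of $W=0$, that is, the rational maps. The group $G$ of triples $g=(O,a,\lambda)\in SO(3)\times\R^2\times\R^+$ acts on them by
\[
Q_g(x)=O\,Q\Big(\frac{x-a}\lambda\Big).
\]
In degree one there is a single orbit, namely that of the \emph{ground state}
\[
Q^1(x)=\frac{(2x_1,2x_2,1-|x|^2)}{1+|x|^2}.
\]
By the rigidity theorem of Bernand-Mantel, Muratov and Simon \cite[Theorem 2.4]{BMS}, see also \cite{Top}, every map of degree one satisfies
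\begin{equation}\label{rigid}
\inf_{g\in G}\|\nabla(u-Q^1_g)\|_{L^2}^2\les E(u)-4\pi .
\end{equation}
So a solution with energy slightly above $4\pi$ never leaves a small neighborhood of this orbit. Since the orbit is not compact, this says little about the dynamics.

\subsection{A brief history of the problem}
The dynamics near harmonic maps have been studied mainly in the $m$-equivariant class, where \eqref{SM} reduces to a problem in one space variable. For $m\geq3$ the harmonic maps are asymptotically stable in the energy space, by the work of Gustafson, Kang and Tsai \cite{GKT1,GKT2} and of Gustafson, Nakanishi and Tsai \cite{GNT}. For $m=1$, Bejenaru and Tataru \cite{BT} proved instability in the energy space and stability in a stronger norm. Blow-up solutions in this class were constructed by Merle, Rapha\"el and Rodnianski \cite{MRR}, by Perelman \cite{Pe}, and by Jendrej, Xu, Yuan and Zhao \cite{JXYZ}. For equivariant results in other energy ranges see \cite{BIKT2,Yin}.

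The case $m=2$ was treated by Bejenaru, Pillai and Tataru \cite{BPT}, and their paper is our starting point. They discovered that $W$ obeys dispersive bounds on the whole interval of existence, no matter how far the solution travels along the soliton family. They also identified the quantity which makes this possible. In our normalization it is $\|\lambda'\|_{L^2_t}$. The introduction of \cite{BPT} singles out the general problem, for data close to a harmonic map in $\dot H^1$ and without symmetry, as a natural and very difficult one.

For wave maps without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} described the finite time singularities with energy just above that of the ground state. Their proof depends on finite speed of propagation and on channels of energy. We are not aware of a result of this type for \eqref{SM}.

\subsection{The main results}
Our first theorem describes all smooth solutions near the ground state.

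\begin{theorem}\label{t:one}
There exists $\delta_0>0$ with the following property. Let $u$ be a smooth solution of \eqref{SM} of degree one, with maximal forward interval of existence $[0,T)$ and energy
\[
E(u)=4\pi+\delta^2,\qquad 0\leq\delta\leq\delta_0 .
\]
Then there is a smooth curve $g(t)=(O(t),a(t),\lambda(t))$ such that $\|\nabla(u(t)-Q^1_{g(t)})\|_{L^2}\les\delta$ and
\begin{equation}\label{main}
\|W\|_{L^4([0,T)\times\R^2)}+\big\||\nabla u|\,|W|\big\|_{L^2([0,T)\times\R^2)}+\big\||a'|+|\lambda'|+\lambda|O'|\big\|_{L^2(0,T)}\les\delta .
\end{equation}
Furthermore:

\emph{(a)} If $T<\infty$, then $a(t)$ converges and $\lambda(t)=o(\sqrt{T-t})$ as $t\to T$. There is a map $u^*$ of degree zero and energy $\delta^2$ such that
\begin{equation}\label{res-a}
\lim_{t\to T}\big\|\nabla\big(u(t)-Q^1_{g(t)}-u^*\big)\big\|_{L^2}=0 .
\end{equation}

\emph{(b)} If $T=\infty$, then $|a(t)|+\lambda(t)=o(\sqrt t)$. There is $f_+\in\dot H^1(\R^2;\C)$ with $\frac12\|\nabla f_+\|_{L^2}^2=\delta^2$ such that $f(t)=e^{it\Delta}f_+$ satisfies
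\begin{equation}\label{res-b}
\lim_{t\to\infty}\big\|\nabla u(t)-\nabla Q^1_{g(t)}-(\Re\nabla f)\,\mathbf e_1-(\Im\nabla f)\,\mathbf e_2\big\|_{L^2}=0 .
\end{equation}
Here $\mathbf e_1,\mathbf e_2$ are $\R^3$-valued fields with $\|\mathbf e_j(t)\|_{L^\infty}+\|\nabla\mathbf e_j(t)\|_{L^2}\les1$. They form an oriented orthonormal frame of $T_u\S^2$ in the region $|x-a(t)|\geq2\lambda(t)$.
\end{theorem}

The implicit constants are absolute. In particular they do not depend on $T$, on higher norms of the data, or on the range of $\lambda$. Case (a) does occur \cite{MRR}, and the theorem shows that the single bubble found in the known constructions is the only possible form of blow-up in this energy range. In case (b) we use a moving frame because $\dot H^1$ does not embed in $L^\infty$, so that the radiation need not be close to one fixed tangent plane. The bound \eqref{main} also shows that traveling and precessing solitary waves, which exist in degree zero \cite{Wei,CH}, do not exist near the ground state.

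Theorem~\ref{t:one} follows from \eqref{rigid} and from the next result, which applies in all degrees.

\begin{theorem}\label{t:all}
Let $Q$ be a finite energy harmonic map of degree $m\geq1$. There exists $\eta_0=\eta_0(Q)>0$ with the following property. Let $u$ be a smooth solution of \eqref{SM} on $[0,T)$ such that
\begin{equation}\label{close}
\sup_{0\leq t<T}\ \inf_{g\in G}\|\nabla(u(t)-Q_g)\|_{L^2}\leq\eta\leq\eta_0,
\end{equation}
and write $E(u)=4\pi m+\delta^2$. Then there is a smooth curve $g(t)$ such that $\|\nabla(u(t)-Q_{g(t)})\|_{L^2}\les\eta$ and \eqref{main} holds, with constants depending only on $Q$.

If $[0,T)$ is the maximal forward interval of existence, then \emph{(a)} and \emph{(b)} hold with $Q^1_{g(t)}$ replaced by $(Q(t))_{g(t)}$. Here $Q(t)$ is a harmonic map of degree $m$ with $\|\nabla(Q(t)-Q)\|_{L^2}\les\eta$. If $m=1$, then $Q(t)=Q$.
\end{theorem}

For $m$-equivariant maps in the class of the equivariant harmonic map, \eqref{close} follows from the smallness of $\delta$ \cite{GKT1}. So for smooth solutions, Theorem~\ref{t:all} extends the $L^4$ bound and the modulation bounds of \cite[Theorem 1.3]{BPT} to every $m\geq 1$. Without symmetry and for $m\geq2$, \eqref{close} is a genuine hypothesis, because maps of small excess energy may split into several bubbles \cite{Ru}. We make no claim about that regime, nor about the construction of solutions for data which are only in $\dot H^1$.

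\section{Definitions and notations}\label{s:def}

Implicit constants may depend on the harmonic map $Q$, which is fixed from now on. We write $\la f,h\ra=\int f\bar h$. Unless otherwise stated, space-time norms are taken over a compact time interval $I=[t_0,t_1]$.

The Littlewood--Paley projectors $P_k$ have real symbols supported in $2^{k-1}\leq|\xi|\leq2^{k+1}$, and $\sum P_k=1$. We set
\[
K_k(x)=4^k\la2^kx\ra^{-10},\qquad f^*_k=K_k*|P_kf|,
\]
so that $|P_kf|+2^{-k}|\nabla P_kf|\les f_k^*$. The Hardy--Littlewood maximal function is denoted by $\cM$.

We fix a radial $\kappa\in C_c^\infty(|x|<1)$ with $\kappa\geq0$ and $\int\kappa=1$, and write $\kappa_\rho=\rho^{-2}\kappa(\cdot/\rho)$. We denote by $\gf(f)$ the sum of the square functions $(\int_0^\infty|k_\rho*f|^2\,d\rho/\rho)^{1/2}$ over the mean zero kernels $k=x_j\kappa$ and $k=\partial_j\kappa$. The operator $\gf$ is bounded on $L^2$, on $L^4$, and on $L^{10}$ with the $A_{10}$ weight $\la x\ra^{15}$.

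\subsection{The moving coordinates}
Suppose that we are given $C^1$ functions $a(t)$ and $\lambda(t)>0$, and a function $\varpi\geq|a'|+|\lambda'|$. We set
\[
y=\frac{x-a(t)}{\lambda(t)},\qquad \frac{ds}{dt}=\frac1{\lambda^2},\qquad\cB=\|\varpi\|_{L^2(I)}+\|\lambda\varpi\|_{L^\infty(I)} .
\]
For a function $f(t,x)$ and a function $h(y)$ we write
\[
\tilde f(t,y)=f(t,a+\lambda y),\qquad h_t(x)=\lambda^{-2}h(y).
\]
With the Gaussian $\chi(y)=(4\pi)^{-1}e^{-|y|^2/4}$, we define
\[
[f](t)=\la f(t),\chi_t\ra,\qquad f^\circ=\tilde f-[f].
\]
The weighted norms in $y$ are
\[
\|h\|_{H^\gamma_\nu}=\|\la y\ra^{-\nu}h\|_{H^\gamma}.
\]
The dual of $H^\gamma_\nu$ is $H^{-\gamma}_{-\nu}$, and constants belong to $H^\gamma_\nu$ when $\nu>1$.

\subsection{Space-time norms}
The small absolute constant $c_0$ below is chosen in Lemma~\ref{l:free}.

\begin{definition}
Let $e\in\{1,2\}$. A locally Lipschitz function $w(t,x_e)$ is \emph{$k$-admissible} if
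\[
0\leq w\leq1,\qquad\partial_ew\geq0,\qquad|\partial_tw|\leq c_02^k\partial_ew+\mu(t),\qquad\|\mu\|_{L^1(I)}\leq1 .
\]
A function $V(t,x)\geq0$ is a \emph{$k$-weight} if, for both $e=1$ and $e=2$, there is a $k$-admissible $w(t,x_e)$ with $V\leq2^k\partial_ew$.
\end{definition}

Thus a $k$-weight travels slowly compared with waves of frequency $2^k$. For arbitrary functions of $(t,x)$ we define
\[
\|f\|_{S_k}=\|f\|_{L^\infty L^2}+\|f\|_{L^4}+\sup_{V\ k\text{-weight}}\|V^{\frac12}f\|_{L^2},\qquad
\|f\|_X=\sup_{k\in\Z}\ \sup_{\|v\|_{S_k}\leq1}2^{\frac k2}\|fv\|_{L^2}.
\]
These norms are monotone in $|f|$ and in $I$, and invariant under translations in $x$. Hence convolution with $K_j$ is bounded on $S_k$ and on $X$, and
\begin{equation}\label{Xav}
\|(K_j*|f|^2)^{\frac12}\|_X\les\|f\|_X .
\end{equation}
If $f$ has spectrum in $|\xi|\les2^k$, then Bernstein's inequality gives
\begin{equation}\label{bern}
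\|f\|_{S_k}\les(1+4^k|I|)^{\frac12}\|f\|_{L^\infty L^2}.
\end{equation}

We let $\|v\|_S$ be the infimum of $(\sum\|v_k\|_{S_k}^2)^{1/2}$ over all decompositions $v=\sum v_k$ in which $v_k$ has spectrum in $2^{k-1}\leq|\xi|\leq2^{k+1}$. Then $S\subset L^\infty L^2\cap L^4$. Solutions are measured in the stronger norm
\[
\|\Psi\|_{S^\sharp}^2=\sum_k\Big(\|P_k\Psi\|_{S_k}^2+2^{-k}\|P_k\Psi\|_X^2\Big).
\]
These norms do not control the average at the soliton, so we also set
\[
\|v\|_Z=\|v\|_S+\|[v]\|_{L^2_t},\qquad\|\Psi\|_{Z^\sharp}=\|\Psi\|_{S^\sharp}+\|[\Psi]\|_{L^2_t}.
\]
The dual norms $S_k^*$, $S^*$, $Z^*$ refer to the pairing $\int_I\la F,v\ra\,dt$, and are only applied to functions $F\in L^1L^2$. Directly from the definitions,
\[
\sum_k\|P_kF\|_{S_k^*}^2\les\|F\|_{S^*}^2,\qquad\iint|F||v|\leq\|F\|_{S_k^*}\|v\|_{S_k}.
\]

\section{An outline of the paper}

\subsection{The gauge}
In an orthonormal frame, $W$ becomes a complex function $q$ which solves a magnetic Schr\"odinger equation. The small data theory uses the caloric gauge \cite{Tao,BIKT}, which is based on the harmonic map heat flow. Near $Q$ that flow may itself blow up. In Section~\ref{s:gauge} we replace it by linear mollification of $u$. This degenerates only at the core of the soliton, where we correct it by hand. The resulting equation is driven by an operator $H$ with short range coefficients, which is translated by $a(t)$ and dilated by $\lambda(t)$.

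\subsection{Elliptic analysis}
In Section~\ref{s:ell} we split $\nabla u$ into a part localized at the soliton and a part which inherits the dispersive bounds of $q$.

\subsection{The free flow}
Section~\ref{s:free} contains the bilinear estimates. They come from Morawetz identities whose weight is built from the density of the slower wave. This idea goes back to Planchon and Vega \cite{PV}, and was developed for Schr\"odinger maps and quasilinear flows in \cite{Sm,DS,IT,DM}. We also study waves emitted by a moving point source. The two dimensional zero resonance produces a logarithmic divergence there. We isolate it in a positive quadratic form $\Lambda$.

\subsection{The linear $H$ flow}
The main step is Theorem~\ref{t:lin}. As in \cite{BPT}, the motion of the soliton is controlled through the $L^2_t$ norm of its speed, so the soliton may travel and shrink without bound. Unlike \cite{BPT}, we use no distorted Fourier transform. We compare the moving and the frozen free propagators modulo constants, which reduces the estimate to a Liouville theorem for $H$. The zero energy solutions of $H$ with logarithmic growth are excluded using $\Lambda$.

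\subsection{The nonlinear analysis}
The remaining terms are estimated in Section~\ref{s:non}. In Section~\ref{s:final} we close the bootstrap and derive the asymptotics.

\section{The gauge representation of the equation}\label{s:gauge}

In Sections~\ref{s:gauge}, \ref{s:ell}, \ref{s:non} and \ref{s:final}, $u$ is a solution as in Theorem~\ref{t:all}, with $\eta>0$. We note that $|\nabla^kQ|\les_k\la y\ra^{-1-k}$ for $k\geq1$. The function $b_Q=\frac12|\nabla Q|^2$ is positive away from finitely many points and has integral $4\pi m$.

\subsection{The reduced field}
From $\partial_1u=W-u\times\partial_2u$ and $\partial_2u=u\times\partial_1u-u\times W$ we obtain
\begin{gather}
\Delta u=\dv\cW-2\,\partial_1u\times\partial_2u,\qquad\cW=(W,-u\times W),\label{ell}\\
u_t=\partial_1(u\times W)+\partial_2W.\label{ut}
\end{gather}
Let $(e_1,e_2=u\times e_1)$ be an orthonormal frame of $T_u\S^2$. For $\mu\in\{t,1,2\}$ set
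\[
\psi_\mu=\partial_\mu u\cdot(e_1+ie_2),\qquad A_\mu=\partial_\mu e_1\cdot e_2,\qquad D_\mu=\partial_\mu+iA_\mu .
\]
Then $D_\mu\psi_\nu=D_\nu\psi_\mu$ and $dA=-u^*\omega$, where $\omega$ is the area form of $\S^2$. Since $[0,T)\times\R^2$ is simply connected, every smooth one-form $A$ with $dA=-u^*\omega$ comes from such a frame.

The vector $W$ is represented by $q=\psi_1+i\psi_2$, and \eqref{SM} reads $\psi_t=i(D_1-iD_2)q$. Applying $D_1+iD_2$ and using $[D_1,D_2]=-ib$, we get
\begin{equation}\label{q}
(iD_t+D_jD_j-b)\,q=0 .
\end{equation}

\subsection{The modulation parameters}
The six functions $\xi\times Q$ (with $\xi$ in a basis of $\R^3$), $\partial_jQ$ and $y\cdot\nabla Q$ are linearly independent. Indeed, a relation involving any of the last three would make the finite measure $b_Q\,dy$ invariant under a group of translations or dilations. We fix a dual family $Y_1,\dots,Y_6\in C_c^\infty(\R^2;\R^3)$, supported in a ball $B$.

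\begin{lemma}\label{l:mod}
For each $t$ there is a unique $g(t)\in G$ such that $\bv=O^{-1}\tilde u-Q$ satisfies
\begin{equation}\label{v}
\|\nabla\bv\|_{L^2}+\|\bv\|_{H^0_2}\leq C\eta,\qquad\la\bv,Y_i\ra=0,\quad i=1,\dots,6 .
\end{equation}
The curve $g$ is smooth, $\delta\les\eta$, and $\varpi:=|a'|+|\lambda'|+\lambda|O'|$ satisfies
\begin{equation}\label{speed}
\varpi\les\|\tilde W\|_{L^2(B)},\qquad\lambda\varpi\les\delta .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\|\nabla\bv\|_{L^2}\les\eta$. Poincar\'e's inequality on the sphere gives a bounded constant vector $c$ with $\|\bv-c\|_{H^0_2}\les\eta$. Since $|Q+\bv|=1$, we get $\||c|^2+2c\cdot Q\|_{H^0_2}\les\eta$. As $Q$ is onto, this implies $|c|\les\eta$, and so $\|\bv\|_{H^0_2}\les\eta$. Writing $W[Q+\bv]-W[Q]$ in terms of $\bv$ gives $\|W\|_{L^2}\les\eta$. By \eqref{bog} the degree is then $m$, and $\delta\les\eta$.

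The derivative of $(\la\bv,Y_i\ra)_i$ with respect to $g$ is invertible, uniformly for small $\eta$. So the implicit function theorem gives existence, local uniqueness and smoothness. If $\|\nabla(Q_g-Q)\|_{L^2}$ is small, then comparing the energy densities shows that $(a,\lambda)$ is close to $(0,1)$, and then $O$ is close to the identity. This gives uniqueness. Finally we differentiate the orthogonality conditions in time. By \eqref{ut}, the contribution of $u_t$ is $O(\lambda^{-1}\|\tilde W\|_{L^2(B)})$, and \eqref{speed} follows.
\end{proof}

\subsection{The mollified gauge}
Extend $\omega$ to $\R^3$ by $\omega_n(V_1,V_2)=f(|n|)\,n\cdot(V_1\times V_2)$, where $f$ is smooth and $f(r)=r^{-3}$ for $r\geq\frac12$. Then $d\omega$ is supported in $|n|\leq\frac12$. With $n=\kappa_\rho*u$, define the space-time forms
\[
\alpha[u]=\int_0^\infty\omega_n(\partial_\rho n,dn)\,d\rho,\qquad\Omega[u]=\int_0^\infty\iota_{\partial_\rho}(n^*d\omega)\,d\rho .
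\]
Both are invariant under constant rotations of $u$. Note that $\partial_\rho n=-\sum_j(x_j\kappa)_\rho*\partial_ju$. We have $|\partial_\rho n|+|\nabla n|\les\rho^{-1}$ and $|\partial_tn|\les\rho^{-2}$. Thus $\alpha[u]$ is smooth, with bounded derivatives on compact time intervals. Integrating Cartan's formula in $\rho$ gives
\begin{equation}\label{cartan}
-u^*\omega=d\alpha[u]+\Omega[u].
\end{equation}
Bernstein's inequality and Schur's test give
\begin{equation}\label{bernrho}
\int_0^\infty\|\rho\,\kappa_\rho*F\|_{L^\infty}^2\,\frac{d\rho}\rho\les\|F\|_{L^2}^2 .
\end{equation}
By Cauchy--Schwarz in $\rho$, \eqref{bernrho} and \eqref{ut}, the spatial and time components of $\alpha$ satisfy
\begin{equation}\label{alpha}
|\alpha_x[u]|\les\gf(\nabla u),\qquad|\alpha_t[u]|\les\gf(\nabla u)\,\gf(\cW).
\end{equation}

We compare $u$ with $u^0(t,x)=Q(y)$. The forms $\alpha[u^0]$ and $\Omega[u^0]$ are the pull-backs of $\alpha[Q]$ and $\Omega[Q]$ under $(t,x)\mapsto y$.

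The quantity $1-|n|^2$ is the variance of $u$ with respect to $\kappa_\rho(x-\cdot)$. The variance of $\bv$ is $O(\eta^2)$ by Poincar\'e's inequality. That of $Q$ tends to zero when $(y,\rho/\lambda)$ leaves the compact subsets of $\R^2\times\R^+$. Hence the integrand of $\Omega[u]$ is supported in a fixed compact set in these variables. In the coordinates $(t,y)$ we can therefore write
\[
\Omega[u]-\Omega[u^0]=\Omega_{12}\,dy_1\wedge dy_2+dt\wedge\Omega_0,
\]
with coefficients supported in a fixed ball. By \eqref{v}, \eqref{ut} and \eqref{speed}, all $y$ derivatives of $\Omega_{12}$ and of $\lambda^2\Omega_0$ are $O(\eta)$. This form is closed by \eqref{cartan}. Moreover $\int\Omega_{12}\,dy=0$, because $u$ and $Q$ have the same degree, while $\alpha_x\in L^2$ and $d\alpha_x\in L^1$.

Let $\mathcal P$ be a linear operator which solves $d\mathcal Ph=h\,dy_1\wedge dy_2$ with compact support, for $h$ of mean zero. The one-form $\partial_t\mathcal P\Omega_{12}-\Omega_0=\mathcal P(d_y\Omega_0)-\Omega_0$ is closed and compactly supported. So it equals $d_y\beta^c_0$ for a compactly supported function $\beta^c_0$. Then $\beta^c=\beta_0^c\,dt+\mathcal P\Omega_{12}$ satisfies $d\beta^c=\Omega[u]-\Omega[u^0]$. It is supported in $|y|\les1$, and in the coordinates $(t,x)$ it obeys
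\begin{equation}\label{betac}
\lambda|\beta^c_x|+\lambda^2|\nabla\beta^c_x|+\lambda^2|\beta^c_t|\les\eta .
\end{equation}

In polar coordinates $(r,\vartheta)$ for $y$, set
\[
A^Q=\Big(-2m+\int_r^\infty b_Q(r',\vartheta)\,r'\,dr'\Big)d\vartheta,\qquad r\geq1 .
\]
The circulation of this form is minus the enclosed integral of $b_Q$. So it extends smoothly to $\R^2$ with $dA^Q=-Q^*\omega$. Let $A^0$ be its pull-back to space-time. Our gauge is
\begin{equation}\label{A}
A=A^0+\beta,\qquad\beta=\alpha[u]-\alpha[u^0]+\beta^c .
\end{equation}
By \eqref{cartan} we have $dA=-u^*\omega$, so $A$ determines a frame. By \eqref{alpha} and \eqref{betac}, $\|\beta_x\|_{L^2}\les1$.

\subsection{The complete setup of the problem}
The form $A^Q$ has long range. We remove its tail by embedding $\C$ into $\C^2$. Take smooth real radial functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ near $0$ and $\chi_2=1$ for $|y|\geq2$. Define the unitary matrix
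\[
\mathsf M(y)=\begin{pmatrix}\chi_1&-\chi_2e^{2im\vartheta}\\ \chi_2e^{-2im\vartheta}&\chi_1\end{pmatrix},
\]
and let $\zeta$ be its first column. The Hermitian matrix valued form
\[
\cA=\mathsf M\diag(A^Q,-A^Q)\mathsf M^*+i(d\mathsf M)\mathsf M^*
\]
equals $\diag(-1,1)(A^Q+2m\,d\vartheta)$ for $|y|\geq2$. So it is $O(\la y\ra^{-3})$, together with all its derivatives. We set
\begin{equation}\label{H}
H=-(\nabla+i\cA)^2+b_Q=-\Delta+\cV .
\end{equation}
The operator $\cV$ is symmetric, of first order, and maps $H^\gamma_\nu$ to $H^{\gamma-1}_{\nu-3}$. The operator $\mathsf M^*H\mathsf M$ is diagonal, with entries $-(\nabla\pm iA^Q)^2+b_Q$. We write $\cV_t$ for $\lambda^{-2}\cV$ acting in the variable $y$, and $\cA^0$ for the pull-back of $\cA$.

If $(iD_t+D_jD_j-b)\phi=f$, then $\Psi=\zeta(y)\phi$ solves
\begin{equation}\label{Psi}
(i\partial_t+\Delta-\cV_t)\Psi=\cN\Psi+\zeta f,
\end{equation}
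where
\begin{equation}\label{N}
\begin{gathered}
\cN\Psi=-2i\beta_x\cdot\nabla\Psi-i(\dv\beta_x)\Psi+U\Psi,\\
U=\cA^0_t+\beta_t+2\beta_x\cdot\cA^0_x+|\beta_x|^2+b-\lambda^{-2}b_Q(y).
\end{gathered}
\end{equation}
Our main unknown is $\Psi_q=\zeta q$, for which $f=0$. To return to $W$ we use the $3\times2$ matrix $\cE=(e_1-ie_2)\zeta^*$:
\begin{equation}\label{E}
W=\Re(\cE\Psi_q),\qquad u\times W=\Re(i\cE\Psi_q),\qquad\|\cE\|_{L^\infty}+\|\nabla\cE\|_{L^2}\les1 .
\end{equation}
The last bound holds because $|\nabla\cE|\les|\nabla u|+|\beta_x|+\lambda^{-1}\la y\ra^{-3}$.

\section{Elliptic analysis}\label{s:ell}

\begin{proposition}\label{p:ell}
We can write $\nabla u=\psi^0+\psi^\ell+\psi^r$, where $\psi^0=\nabla Q_g$ and, at each time,
\begin{equation}\label{ell1}
\|\la y\ra^{\frac32}\lambda\tilde\psi^\ell\|_{L^{10}_y}\les\eta,\qquad\|\psi^r\|_{L^4}\les\|W\|_{L^4}.
\end{equation}
In addition, on every compact time interval,
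\begin{equation}\label{ell2}
\sum_j2^{-j}\|P_j\psi^r\|_X^2\les\sum_j2^{-j}\|P_j\Psi_q\|_X^2 .
\end{equation}
\end{proposition}

\begin{proof}
For the fixed time statements we may assume that $g$ is the identity. Set
\begin{equation}\label{J}
\begin{split}
J(\bv,F)&=\partial_1\bv\times\partial_2F-\partial_2\bv\times\partial_1F\\
&=\partial_2(\partial_1\bv\times F)-\partial_1(\partial_2\bv\times F)=\partial_1(\bv\times\partial_2F)-\partial_2(\bv\times\partial_1F),
\end{split}
\end{equation}
and let $\cT$ act on gradient fields by $\cT\nabla F=-\nabla\Delta^{-1}J(\bv,F)$. Subtracting \eqref{ell} for $Q$ from \eqref{ell} for $u$ gives
\begin{equation}\label{vid}
(1-\cT)\nabla\bv=\nabla\Delta^{-1}\dv\cW+2\cT\nabla Q .
\end{equation}
The operator $\cT$ has norm $O(\eta)$ on $L^2$ by Wente's inequality \cite{CLMS}. We can therefore define
\[
\psi^r=(1-\cT)^{-1}\nabla\Delta^{-1}\dv\cW,\qquad\psi^\ell=2(1-\cT)^{-1}\cT\nabla Q .
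\]
The inequalities of H\"older and Hardy--Littlewood--Sobolev show that $\cT$ also has norm $O(\eta)$ on $L^4$. This gives the second bound in \eqref{ell1}.

For the first one we use the fact that, if $\int J=0$, then
\begin{equation}\label{wHLS}
\|\la y\ra^{\frac32}\nabla\Delta^{-1}J\|_{L^{10}}\les\|\la y\ra^{\frac32}J\|_{L^{5/3}} .
\end{equation}
To see this, note that for $|y|\geq2$ the cancellation gives
\[
|\nabla\Delta^{-1}J(y)|\les\int_{|y'|\geq|y|/2}\Big(\frac1{|y-y'|}+\frac1{|y|}\Big)|J|\,dy'+\frac1{|y|^2}\int_{|y'|\leq|y|/2}|y'||J|\,dy' .
\]
Consider the contribution of $|y'|\approx2^{n'}$ to the weighted norm on $|y|\approx2^n$. For $n'=n+O(1)$, and in the region $|y|+|y'|\les1$, we use the Hardy--Littlewood--Sobolev inequality. Otherwise H\"older's inequality gives a factor $2^{-3|n-n'|/10}$. This proves \eqref{wHLS}.

The Jacobian $J(\bv,F)$ has mean zero when $\nabla F\in L^2$. So \eqref{wHLS} shows that $\cT$ has norm $O(\eta)$ on the space $\la y\ra^{-3/2}L^{10}\subset L^2$. This space contains $\nabla Q$, and \eqref{ell1} follows.

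For \eqref{ell2} we return to the original variables, and note that $(K_j*|h|^2)^{1/2}\les2^j\|h\|_{L^2}$. Let $f=\nabla F$. We use the first form of $J$ in \eqref{J} for $P_{\leq j}F$, and the second form for $P_lF$ with $l>j$. By Cauchy--Schwarz,
\[
|P_j\cT f|\les\eta\,(K_j*|P_{\leq j}f|^2)^{\frac12}+\eta\sum_{l>j}2^{j-l}(K_j*|f_l^*|^2)^{\frac12}.
\]
Then \eqref{Xav} yields
\[
2^{-\frac j2}\|P_j\cT f\|_X\les\eta\sum_l2^{-\frac{|j-l|}2}\,2^{-\frac l2}\|P_lf\|_X .
\]
So $\cT$ has norm $O(\eta)$ for the norm appearing in \eqref{ell2}.

It remains to bound $\nabla\Delta^{-1}\dv\cW$ in this norm. We use \eqref{E}. For $l>j$ we write $P_l\Psi_q=\dv(\nabla\Delta^{-1}P_l\Psi_q)$ and integrate by parts. The derivative falls either on the kernel of $P_j\nabla\Delta^{-1}\dv$ or on $\cE$. We obtain the same pointwise bound as above, with $f$ replaced by $\Psi_q$ and without the factor $\eta$. This proves \eqref{ell2}.
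\end{proof}

\section{The free Schr\"odinger equation}\label{s:free}

In this section and the next, $a$ and $\lambda$ are arbitrary $C^1$ functions on $I$ with $\cB\leq1$.

\subsection{Properties of function spaces}
Let $r(t)\geq2^{-k}$, with $|r'|\leq\varpi$, and consider
\begin{equation}\label{arctan}
w=c\Big(\frac\pi2+\arctan\frac{x_e-a_e}r\Big).
\end{equation}
With $z=(x_e-a_e)/r$ we have
\[
|\partial_tw|\leq\varpi(1+|z|)\partial_ew\leq c_02^k\partial_ew+\frac{\varpi^2(1+|z|)^2\partial_ew}{c_02^k}\leq c_02^k\partial_ew+\frac{Cc}{c_0}\varpi^2 .
\]
So $w$ is $k$-admissible if $c$ is small. It follows that
\begin{equation}\label{solw}
2^kr(r+|x-a|)^{-2}\quad\text{is a bounded multiple of a $k$-weight.}
\end{equation}
With $r_k=\lambda+2^{-k}$ we define the fixed time local norms
\[
L_k(v)^2=\int\frac{2^kr_k}{(r_k+|x-a|)^2}\,|v_k^*|^2\,dx,\qquad L(v)^2=\sum_kL_k(v)^2 .
\]
Replacing $v_k^*$ by $P_kv$ here gives an equivalent quantity. Only three terms of a decomposition $v=\sum v_l$ contribute to $P_kv$. Hence for each $v\in S$ there is a sequence $c_k(v)$ such that, for all $f\in X$,
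\begin{equation}\label{ck}
\|fv_k^*\|_{L^2}\les2^{-\frac k2}\|f\|_X\,c_k(v),\qquad\|L_k(v)\|_{L^2_t}\les c_k(v),\qquad\|c_k(v)\|_{\ell^2}\les\|v\|_S .
\end{equation}

We set $\chi^{(n)}=4^{-n}\chi(2^{-n}\cdot)-4^{1-n}\chi(2^{1-n}\cdot)$ and, for functions of $y$,
\[
\mathcal J(h)^2=\sum_{n\geq1}|\la h,\chi^{(n)}\ra|^2 .
\]

\begin{lemma}\label{l:loc}
Let $1<\nu<2$. At each time we have $|[P_kv]|\les L_k(v)$ and
\[
\|v^\circ\|_{H^{1/2}_\nu}+\mathcal J(\tilde v)\les L(v).
\]
If $v$ has spectrum in $|\xi|\les\lambda^{-1}$, then also $\|v^\circ\|_{H^1_\nu}\les L(v)$.
\end{lemma}

\begin{proof}
We may assume that $a=0$ and $\lambda=1$. For $k\geq0$ and $\gamma=0,1$,
\[
\|P_kv\|_{H^\gamma_1}\les2^{k(\gamma-\frac12)}L_k .
\]
By interpolation, these pieces are square summable in $H^{1/2}_1$. Their averages are $O(2^{-k/2}L_k)$.

For $k<0$ we have
\begin{equation}\label{lowk}
v_k^*\les L_k\quad\text{for }|y|\leq2^{-k},\qquad\||y|^{-1}v_k^*\|_{L^2(|y|\geq2^{-k})}\les L_k .
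\end{equation}
On the ball $|y|\leq2^{-k}$ this gives $|(P_kv)^\circ|\les2^k\la y\ra L_k$. Therefore $\|(P_kv)^\circ\|_{H^1_\nu}\les2^{k(\nu-1)}L_k$, which is summable.

Finally, $\chi^{(n)}$ has mean zero and lives at scale $2^n$. Hence $|\la P_kv,\chi^{(n)}\ra|\les2^{-|k+n|}L_k$, and the bound for $\mathcal J$ follows.
\end{proof}

We record two consequences of Lemma~\ref{l:loc} and \eqref{ck}. First,
\begin{equation}\label{Zloc}
\|\tilde v\|_{L^2_tH^{1/2}_\nu}+\|\mathcal J(\tilde v)\|_{L^2_t}\les\|v\|_Z,\qquad1<\nu<2 .
\end{equation}
Second, if $\Sigma(t,y)$ has mean zero in $y$, then $\la\lambda^{-2}\Sigma,v\ra_{L^2_x}=\la\Sigma,v^\circ\ra_{L^2_y}$, and so
\begin{equation}\label{meanzero}
\|\lambda^{-2}\Sigma\|_{S^*}\les\|\Sigma\|_{L^2_tH^{-1/2}_{-3/2}} .
\end{equation}

\subsection{Morawetz, Strichartz and bilinear bounds}
Write $1=\Pi_1+\Pi_2$, where $\Pi_e$ has a real symbol which is homogeneous of degree zero, smooth away from the origin, and supported in $|\xi_e|\geq|\xi|/2$.

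\begin{lemma}\label{l:free}
If $(i\partial_t+\Delta)\Psi=F\in L^1L^2$, then
\begin{equation}\label{freek}
\|P_k\Psi\|_{S_k}+2^{-\frac k2}\|P_k\Psi\|_X\les\|P_k\Psi(t_0)\|_{L^2}+\|P_kF\|_{S_k^*}.
\end{equation}
Consequently $\|\Psi\|_{S^\sharp}\les\|\Psi(t_0)\|_{L^2}+\|F\|_{S^*}$. The same bounds hold with data at $t_1$.
\end{lemma}

\begin{proof}
\emph{a) The weighted bound.} Let $(i\partial_t+\Delta)f=h$, where $f$ has spectrum in $2^{k-2}\leq|\xi|\leq2^{k+2}$, and set $f_e=\Pi_ef$. Let $w(t,x_e)$ be $k$-admissible, and let $w^\natural$ be its convolution in $x_e$ with the Poisson kernel of width $(c_02^k)^{-1}$. Then $w^\natural$ is $k$-admissible, and $|\partial_e^3w^\natural|\les c_0^24^k\partial_ew^\natural$. Also, $\partial_ew^\natural$ varies by a factor at most $C\la2^kd\ra^2$ over distances $d$. Since $|f_e|\les2^{-k}K_k*|\partial_ef_e|$, we get
\[
4^k\int\partial_ew^\natural|f_e|^2\les\int\partial_ew^\natural|\partial_ef_e|^2,
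\]
with a constant independent of $c_0$. Since $|f_e|^2\les K_k*|f_e|^2$, we also have $\int\partial_ew|f_e|^2\les c_0^{-1}\int\partial_ew^\natural|f_e|^2$.

For the symmetric operator $\gamma_w=-i2^{-k}(w^\natural\partial_e+\frac12\partial_ew^\natural)$ we have the Morawetz identity
\begin{multline*}
\frac d{dt}\la\gamma_wf_e,f_e\ra=2^{-k}\int\Big(2\partial_ew^\natural|\partial_ef_e|^2-\frac12\partial_e^3w^\natural|f_e|^2+\partial_tw^\natural\,\Im(\bar f_e\partial_ef_e)\Big)dx\\
+2\Im\la\Pi_eh,\gamma_wf_e\ra .
\end{multline*}
We fix $c_0$ so small that the first term absorbs the next two, apart from the contribution of $\mu$. Then
\begin{equation}\label{mor}
\frac d{dt}\la\gamma_wf_e,f_e\ra\geq c\,2^k\int\partial_ew\,|f_e|^2\,dx-C\mu(t)\|f\|_{L^2}^2+2\Im\la\Pi_eh,\gamma_wf_e\ra .
\end{equation}
Combining this with the mass identity gives
\begin{equation}\label{mor2}
\|f\|_{L^\infty L^2}^2+\sup_V\|V^{\frac12}f\|_{L^2}^2\les\|f(t_0)\|_{L^2}^2+\iint|h|\,(K_k*|f|),
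\end{equation}
and likewise with $t_1$ in place of $t_0$.

\emph{b) The $L^4$ bound.} Let $\|h'\|_{L^{4/3}}=1$, and let $v$ solve $(i\partial_t+\Delta)v=(P_{k-1}+P_k+P_{k+1})h'$ with $v(t_1)=0$. The Strichartz estimates and \eqref{mor2} give $\|v\|_{S_k}\les1$. Pairing $P_k\Psi$ with $v$ bounds $\|P_k\Psi\|_{L^4}$ by the right side of \eqref{freek}. Together with \eqref{mor2}, this proves the $S_k$ bound. The norm that we absorb here is finite by \eqref{bern}.

\emph{c) The $X$ bound.} Let $f=P_k\Psi$ and $h=P_kF$, and normalize the right side of \eqref{freek} to be $1$. Integrate $|f|^2$ in the variable transverse to $x_e$, and convolve the result with $2^k\la2^kx_e\ra^{-2}$. Let $w(t,x_e)$ be a small multiple of the primitive of this function which vanishes at $-\infty$. Then $0\leq w\leq1$ and $|f|^2\les2^k\partial_ew$. We have
\[
\partial_t|f|^2=-2\dv\Im(\bar f\nabla f)+2\Im(h\bar f),\qquad|f||\nabla f|\les2^kK_k*|f|^2 .
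\]
Hence $|\partial_tw|\leq C2^k\partial_ew+\mu(t)$, where $\mu$ is a small multiple of $\int|f||h|\,dx$ and $\|\mu\|_{L^1}\leq1$. Thus $w$ is $l$-admissible for $l\geq k+C$, and $2^{l-k}|f|^2$ is a bounded multiple of an $l$-weight. This gives $2^{l/2}\|fv\|_{L^2}\les2^{k/2}\|v\|_{S_l}$ for such $l$. For $l<k+C$ the same inequality follows from the $L^4$ bounds.
\end{proof}

\subsection{Waves emitted by a moving source}
Given two times $t,t'$, we write $a_1,\lambda_1$ for the parameters at $t$, and $a_2,\lambda_2$ for those at $t'$. We have
\begin{equation}\label{holder}
|a_1-a_2|+|\lambda_1-\lambda_2|\leq\cB|t-t'|^{\frac12}.
\end{equation}
Hence $d=|t-t'|^{1/2}+\lambda_1+\lambda_2$ is comparable to $|t-t'|^{1/2}+\lambda_j$ for $j=1,2$.

\begin{lemma}\label{l:K0}
The kernel $\cK_0(t,t')=(\lambda_1+\lambda_2+|a_1-a_2|)\,d^{-3}$ defines a bounded operator on $L^2(I)$. For $R\geq1$, its restriction to $|t-t'|\geq R\min(\lambda_1,\lambda_2)^2$ has norm $\les R^{-1/2}+\cB$.
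\end{lemma}

\begin{proof}
We have
\[
\cK_0\les\min(\lambda_1,\lambda_2)\,d^{-3}+|t-t'|^{-\frac32}\Big|\int_{t'}^t\varpi\Big| .
\]
For the first term we use Schur's test. In the restricted region, \eqref{holder} gives $|t-t'|\gtrsim\min(R,\cB^{-2})\lambda_j^2$ for $j=1,2$, which provides the gain. The bilinear form of the second term, applied to $f$ and $h$, is at most
\[
\int\varpi\,\big(|\cdot|^{-\frac34}*|f|\big)\big(|\cdot|^{-\frac34}*|h|\big)\,dt .
\]
This is $\les\cB\|f\|_{L^2}\|h\|_{L^2}$, because convolution with $|t|^{-3/4}$ maps $L^2(\R)$ to $L^4(\R)$.
\end{proof}

\begin{lemma}\label{l:ker}
Let $h$ be a Schwartz function, and let $v$ solve $(i\partial_t+\Delta)v=\theta(t)h_t$ with zero data at $t_0$ or at $t_1$.

\emph{(i)} If $|\alpha|\geq1$, or if $\int h=0$, then $\|\partial_y^\alpha\tilde v(\cdot,y)\|_{L^2_t}\les_{h,\alpha}\la y\ra^{|\alpha|+1}\|\theta\|_{L^2}$.

\emph{(ii)} Assume that $\int h=0$ and $v(t_1)=0$. Set $\Theta(s)=\lambda\theta$, extended by zero, and
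\[
V(s,y)=\lambda\tilde v,\qquad V^0(s,y)=i\int_s^\infty(e^{i(s-s')\Delta}h)(y)\,\Theta(s')\,ds' .
\]
Then, for fixed $h$ and $R$,
\[
\|V-V^0\|_{L^2(s(I);H^1(|y|<R))}\leq o(1)\|\theta\|_{L^2}\qquad\text{as }\cB\to0 .
\]
\end{lemma}

\begin{proof}
By Duhamel's formula, $\tilde v$ is obtained from $\theta$ by integration over $t'<t$ or $t'>t$ against
\[
\cK(t,t',y)=\lambda_2^{-2}\big(e^{i\tau\Delta}h\big)\Big(\frac{a_1-a_2+\lambda_1y}{\lambda_2}\Big),\qquad\tau=\frac{t-t'}{\lambda_2^2}.
\]
The argument $x$ of $e^{i\tau\Delta}h$ satisfies $|x|\les\la y\ra\la\tau\ra^{1/2}$. At such points, the explicit kernel of $e^{i\tau\Delta}$ gives
\[
|\partial^\alpha e^{i\tau\Delta}h|\les\la y\ra^{|\alpha|}\la\tau\ra^{-1-\frac{|\alpha|}2},
\]
and, if $\int h=0$, also $|e^{i\tau\Delta}h|\les\la y\ra\la\tau\ra^{-3/2}$. In the cases listed in (i) we thus have $|\partial_y^\alpha\cK|\les\la y\ra^{|\alpha|+1}\cK_0$, and Lemma~\ref{l:K0} applies.

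For (ii), the change of variables from $\theta(t)$ to $\Theta(s)$ is an $L^2$ isometry, and it turns the kernel into $\lambda_1\lambda_2\cK$. Fix a large $R'$. By \eqref{holder}, as $\cB\to0$ we have
\[
\frac{\lambda_1}{\lambda_2}\to1,\qquad\frac{a_1-a_2}{\lambda_2}\to0,\qquad\tau-(s-s')\to0,
\]
uniformly for $|s-s'|\leq2R'$. So in this region the two kernels and their gradients are uniformly close for $|y|<R$, and Schur's test applies. The region $|s-s'|>2R'$ is contained in $|t-t'|\geq R'\min(\lambda_1,\lambda_2)^2$. There, both kernels have norm $\les_R(R')^{-1/2}+\cB$ by Lemma~\ref{l:K0}.
\end{proof}

A source with nonzero mean excites all frequencies below $\lambda^{-1}$. We measure this effect by
\[
\Lambda(\sigma)=\iint_{I\times I}\frac{\sigma(t')\cdot\bar\sigma(t)}{|t-t'|+\lambda_1^2+\lambda_2^2}\,dt\,dt' .
\]

\begin{lemma}\label{l:point}
Let $z$ solve $(i\partial_t+\Delta)z=\sigma(t)\chi_t$ with zero data at $t_0$ or at $t_1$. Then $\Lambda(\sigma)\geq0$, and
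\begin{gather}
\|z\|_{S^\sharp}^2\les\Lambda(\sigma)+\|\sigma\|_{L^2}^2,\label{z1}\\
\Re\int_I[z]\cdot\bar\sigma\,dt=-\frac1{8\pi}\Lambda(\sigma)+O(\|\sigma\|_{L^2}^2).\label{z2}
\end{gather}
\end{lemma}

\begin{proof}
By time reversal we may take $z(t_0)=0$. With $\ell=\lambda_1^2+\lambda_2^2$, a Gaussian integral gives
\[
[z](t)=-\frac1{4\pi}\int_{t_0}^t\frac{\sigma(t')}{t-t'-i\ell}\exp\Big(-\frac{|a_1-a_2|^2}{4(\ell+i(t-t'))}\Big)\,dt' .
\]
The kernel in this integral equals $(t-t'+\ell)^{-1}+O(\cK_0)$. So \eqref{z2} follows from Lemma~\ref{l:K0}.

For $\mu>0$, set
\[
\sigma^\mu=1_I\,\sigma e^{-\mu\lambda^2},\qquad\theta_\mu(t)=\mu\int_{-\infty}^te^{-\mu(t-t')}\sigma^\mu(t')\,dt' .
\]
Then $\sigma^\mu=\theta_\mu+\mu^{-1}\theta_\mu'$. Expanding $\|\theta_\mu\|_{L^2(\R)}^2$ and integrating in $\mu$ gives
\begin{equation}\label{Lam}
\Lambda(\sigma)=2\int_0^\infty\|\theta_\mu\|_{L^2(\R)}^2\,\frac{d\mu}\mu .
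\end{equation}

Fix $k$ and $\mu\in[4^{k-3},4^{k-2}]$, and let $B_k=\la2^k(x-a)\ra^{-3}$. The source for $P_kz$ is $\sigma^\mu\varphi$, where $\varphi=e^{\mu\lambda^2}P_k\chi_t$. Since $|\xi|^2\geq4\mu$ on the spectrum of $\varphi$, we have
\[
|\varphi|+4^{-k}|\Delta\varphi|\les4^kB_k,\qquad|\partial_t\varphi|\les2^k\varpi\,4^kB_k .
\]
The corrected function $P_kz+i\mu^{-1}\theta_\mu\varphi$ has zero data, and
\[
(i\partial_t+\Delta)(P_kz+i\mu^{-1}\theta_\mu\varphi)=\theta_\mu\varphi+i\mu^{-1}\theta_\mu\Delta\varphi-\mu^{-1}\theta_\mu\partial_t\varphi .
\]
For any function $\theta(t)$ we claim that
\[
\|4^k\theta B_k\|_{S_k^*}\les\|\theta\|_{L^2},\qquad\|\theta B_k\|_{S_k}+2^{-\frac k2}\|\theta B_k\|_X\les\|\theta\|_{L^2}+2^{-k}\|\theta\|_{L^\infty}.
\]
The first bound follows from \eqref{solw} with $r=2^{-k}$. The $S_k$ bound is a direct computation, using $\int\partial_ew\,dx_e\leq1$. For the $X$ bound, we test against $S_l$ using \eqref{solw} with $r=2^{-k}$ when $l\geq k$, and using $L^4$ when $l<k$.

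Lemma~\ref{l:free}, whose proof applies to any solution with spectrum in the $k$-th annulus, now gives
\[
\|P_kz\|_{S_k}+2^{-\frac k2}\|P_kz\|_X\les\|\theta_\mu\|_{L^2}+2^{-k}\|\theta_\mu\|_{L^\infty}.
\]
We square this, average in $\mu$ and sum in $k$. By \eqref{Lam}, the first term contributes $\Lambda(\sigma)$. For the second we use $|\theta_\mu|\les4^ke^{-4^{k-3}|\cdot|}*|\sigma|$. If $n_l$ is the $L^2$ norm of the Fourier transform of $1_I|\sigma|$ on $|\tau|\approx4^l$, then
\[
2^{-k}\|\theta_\mu\|_{L^\infty}\les\sum_l2^{-|k-l|}n_l .
\]
So the second term contributes $\|\sigma\|_{L^2}^2$.
\end{proof}

\section{The linear \texorpdfstring{$H$}{H} Schr\"odinger equation}\label{s:lin}

The goal of this section is the following estimate.

\begin{theorem}\label{t:lin}
There exists $\cB_0=\cB_0(Q)>0$ such that the following holds if $\cB\leq\cB_0$. Let $\Psi\in C(I;H^1)$ solve
\[
(i\partial_t+\Delta-\cV_t)\Psi=F\in L^1L^2 .
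\]
Then
\begin{equation}\label{lin}
\|\Psi\|_{Z^\sharp}\les\|\Psi(t_0)\|_{L^2}+\|F\|_{Z^*}.
\end{equation}
The constant does not depend on $I$, $a$ or $\lambda$.
\end{theorem}

\subsection{The frozen problem}
For $h\in C_c^\infty$ of mean zero, set
\[
r_h(\tau)=(\tau+\Delta-i0)^{-1}h=i\int_{-\infty}^0e^{is(\tau+\Delta)}h\,ds .
\]
For $|s|\geq1$, the function $e^{is\Delta}h$ and its gradient are $O(|s|^{-1}\min(1,\la y\ra/|s|))$. Therefore
\begin{equation}\label{rh}
\|e^{is\Delta}h\|_{H^1_{5/4}}\les_h\la s\ra^{-\frac98}.
\end{equation}
In particular, $r_h$ is a continuous function from $\R$ to $H^1_{5/4}$, also at $\tau=0$.

\begin{lemma}\label{l:liou}
Let $\tau\in\R$, and let $\Phi\in H^{1/2}_{5/4}$ solve $H\Phi=\tau\Phi$. Assume that $\mathcal J(\Phi)<\infty$, and that $\la\Phi,h\ra=\la\cV\Phi,r_h(\tau)\ra$ for all $h\in C_c^\infty$ of mean zero. Then $\Phi=0$.
\end{lemma}

\begin{proof}
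By elliptic regularity, $\Phi\in H^2_{5/4}$. Thus $(\tau+\Delta)\Phi=f$, where $f=\cV\Phi\in H^0_{-7/4}$.

\emph{The case $\tau<0$.} Here $\Phi=(\tau+\Delta)^{-1}f\in H^2$. Since $H\geq0$, we get $\Phi=0$.

\emph{The case $\tau=0$.} The difference $\Phi-\frac1{2\pi}\log|\cdot|*f$ is harmonic and lies in $H^0_{5/4}$, so it is constant. Hence
\[
\lim_{n\to\infty}\la\Phi,\chi^{(n)}\ra=\frac{\log2}{2\pi}\int f .
\]
The finiteness of $\mathcal J(\Phi)$ forces $\int f=0$. Then $\Phi$ is bounded and $\nabla\Phi\in L^2$. We pair the equation with $\Phi$ times a cutoff at scale $R$, and let $R\to\infty$. This gives
\[
\int|(\nabla+i\cA)\Phi|^2+b_Q|\Phi|^2\,dy=0,
\]
so $\Phi=0$.

\emph{The case $\tau>0$.} By hypothesis, $\Phi-(\tau+\Delta+i0)^{-1}f$ is constant. It is annihilated by $\tau+\Delta$, so it vanishes. The symmetry of $\cV$ gives $\Im\la f,\Phi\ra=0$, which means that $\hat f$ vanishes on the circle $|\xi|^2=\tau$. By Agmon's division theorem \cite[Theorem 3.2]{Ag}, dividing such an $f$ by $\tau+\Delta$ costs only one power of the weight. Hence $\Phi\in L^2$.

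The components of $\mathsf M^*\Phi$ are then $L^2$ solutions of $(-(\nabla\pm iA^Q)^2+b_Q)\phi=\tau\phi$. A magnetic Schr\"odinger operator with smooth coefficients, whose field and potential are $O(|y|^{-4})$, has no positive eigenvalues \cite{IU}. Thus $\Phi=0$.
\end{proof}

Fix a sequence $h_i$ which is dense in $C_c^\infty$, and a sequence $h_i^0$ which is dense in the subspace of functions of mean zero.

\begin{lemma}\label{l:frozen}
For each $\varepsilon>0$ there is an integer $n$ such that, for all $\tau\in\R$ and $\Phi\in H^{1/2}_{5/4}$,
\begin{multline*}
\|\Phi\|_{H^0_{3/2}}\leq\varepsilon\big(\|\Phi\|_{H^{1/2}_{5/4}}+\mathcal J(\Phi)\big)\\
+n\sum_{i\leq n}\Big(\la\tau\ra^{-1}|\la(\tau-H)\Phi,h_i\ra|+|\la\Phi,h_i^0\ra-\la\cV\Phi,r_{h_i^0}(\tau)\ra|\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\tau_n,\Phi_n)$ with $\|\Phi_n\|_{H^0_{3/2}}=1$. Along a subsequence, $\tau_n\to\tau\in[-\infty,\infty]$ and $\Phi_n\rightharpoonup\Phi$ in $H^{1/2}_{5/4}$. This space embeds compactly into $H^0_{3/2}$, so $\Phi\neq0$. By Fatou's lemma, $\mathcal J(\Phi)<\infty$. If $\tau$ is infinite, then $\la\Phi,h_i\ra=0$ for all $i$, which is absurd. If $\tau$ is finite, then the continuity of $r_h$ shows that $\Phi$ satisfies the hypotheses of Lemma~\ref{l:liou}. This is again a contradiction.
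\end{proof}

\subsection{Proof of Theorem~\ref{t:lin}}
Let $D$ be the right side of \eqref{lin}, and set
\[
N=\|\tilde\Psi\|_{L^2_tH^{1/2}_{3/2}} .
\]
This is finite because $I$ is compact. We first bound $\Psi$ in terms of $D+N$, and then we show that $N\les D$.

\medskip
\textbf{Step 1: Reduction to the local norm.}
The map $v\mapsto(v,[v])$ embeds $Z$ isometrically into $S\oplus L^2_t$. By the Hahn--Banach theorem we can write
\[
F=F_1+\sigma_1(t)\chi_t,\qquad\|F_1\|_{S^*}+\|\sigma_1\|_{L^2}\les D .
\]
We collect the localized source terms and separate their mean:
\[
\cV\tilde\Psi+\sigma_1\chi=\sigma(t)\chi+\Sigma,\qquad\int\Sigma\,dy=0 .
\]
Since $\cV^*1=O(\la y\ra^{-3})$, we have
\begin{equation}\label{sigma}
\|\sigma\|_{L^2}\les D+\|\tilde\Psi\|_{L^2_tH^0_{3/2}},\qquad\|\Sigma\|_{L^2_tH^{-1/2}_{-3/2}}\les D+N .
\end{equation}
Let $z$ and $z^*$ be the solutions in Lemma~\ref{l:point} which vanish at $t_0$ and at $t_1$, respectively. Then $\Xi=\Psi-z$ solves
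\begin{equation}\label{Xi}
(i\partial_t+\Delta)\Xi=F_1+\lambda^{-2}\Sigma,\qquad\Xi(t_0)=\Psi(t_0).
\end{equation}
By \eqref{meanzero} and Lemma~\ref{l:free}, $\|\Xi\|_{S^\sharp}\les D+N$. Pairing \eqref{Xi} with $z^*$ and using \eqref{z1} gives
\[
\Big|\int_I[\Xi]\cdot\bar\sigma\,dt\Big|\les(D+N)\big(\Lambda(\sigma)^{\frac12}+\|\sigma\|_{L^2}\big).
\]
Now $[z]=[\Psi]-[\Xi]$ and $\|[\Psi]\|_{L^2}\les N$. So \eqref{z2} yields
\[
\Lambda(\sigma)\les(D+N)^2+(D+N)\Lambda(\sigma)^{\frac12}.
\]
Hence $\Lambda(\sigma)\les(D+N)^2$, and we conclude that
\begin{equation}\label{step1}
\|\Psi\|_{Z^\sharp}+\|z\|_{S^\sharp}+\|\Xi\|_{S^\sharp}\les D+N .
\end{equation}

We call a quantity \emph{negligible} if, for every $\varepsilon>0$, it is at most $C_\varepsilon D+\varepsilon N$ whenever $\cB$ is small enough in terms of $\varepsilon$. The geometric mean of $D+N$ and a negligible quantity is negligible. By \eqref{step1}, the theorem follows once we show that $N$ is negligible.

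As a first example, the symmetry of $\cV_t$ gives $\|\Psi\|_{L^\infty L^2}^2\les D^2+D\|\Psi\|_Z$. So $\|\Psi\|_{L^\infty L^2}$ is negligible.

\medskip
\textbf{Step 2: The norm $\|\tilde\Psi\|_{L^2_tH^0_{3/2}}$ is negligible.}
Let $\Phi(s,y)=\lambda\tilde\Psi$ on $s(I)$, extended by zero, and let $\hat\Phi(\tau)$ be its Fourier transform in $s$, normalized so that $i\partial_s$ becomes $\tau$. The $L^2_t$ norms of $\tilde\Psi$ equal the $L^2_s$ norms of $\Phi$. We apply Lemma~\ref{l:frozen} to $\hat\Phi(\tau)$ and take the $L^2_\tau$ norm. By \eqref{Zloc} and \eqref{step1}, the first term on the right contributes $O(\varepsilon(D+N))$. It remains to show that the other terms are negligible, for a fixed test function $h$.

\emph{a) The equation.} On $s(I)$ we have
\[
(i\partial_s-H)\Phi=i\lambda\big(a'\cdot\nabla+\lambda'(1+y\cdot\nabla)\big)\Phi+\lambda^3\tilde F .
\]
We pair this with $\Theta(s)h(y)$, where $\|\Theta\|_{H^1(\R)}\leq1$. The endpoints of $s(I)$ contribute $O(\|\Psi\|_{L^\infty L^2})$, and the first term on the right contributes $O(\cB N)$. The last term contributes $\int\la F,v\ra\,dt$, where $v=\lambda^{-1}\Theta h(y)$.

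We claim that $\|v\|_Z\les_h1$. The bound for $[v]$ is clear. Split $I$ into intervals $I_n$ of length at most one in $s$, all but one having length exactly one. On each of these, $\lambda$ is comparable to a constant $\lambda_n$. By \eqref{bern},
\[
\|P_kv\|_{S_k(I_n)}\les_h\|\Theta\|_{L^\infty(s(I_n))}\min\big(2^k\lambda_n,(2^k\lambda_n)^{-1}\big).
\]
Summing the squares in $k$ and $n$ proves the claim. By duality, the $L^2_\tau$ norm of $\la\tau\ra^{-1}\la(\tau-H)\hat\Phi,h\ra$ is negligible.

\emph{b) The radiation condition.} Let $\int h=0$ and $\|\theta\|_{L^2}=1$, and let $v$, $V$, $V^0$, $\Theta$ be as in Lemma~\ref{l:ker}(ii). By \eqref{meanzero} and Lemma~\ref{l:free} we have $\|v\|_S\les_h1$. By Lemma~\ref{l:ker}(i) we have $\|[v]\|_{L^2}\les_h1$. Pairing the equation for $\Psi$ with $v$ therefore gives
\[
\int\la\Phi,\Theta h\ra\,ds=\int\la\cV\Phi,V\ra\,ds+O_h(D).
\]
Both $V$ and $V^0$ are bounded in $L^2_sH^{1/2}_{5/4}$, by \eqref{Zloc} and \eqref{rh} respectively. Together with Lemma~\ref{l:ker}(ii), this shows that $V-V^0=o(1)$ in $L^2_sH^{1/2}_{7/4}$ as $\cB\to0$. On the other hand, $\cV\Phi$ has norm $\les D+N$ in the dual space. So we may replace $V$ by $V^0$, at the cost of a negligible error.

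The Fourier transform of $V^0$ is $r_h(\tau)\hat\Theta(\tau)$, and $\Theta$ is an arbitrary unit vector in $L^2(s(I))$. Hence the function
\[
\la\Phi(s),h\ra-\Big(\la\cV\hat\Phi,r_h\ra\Big)^{\vee}(s)
\]
is negligible in $L^2(s(I))$. It vanishes to the left of $s(I)$, because the second term is a retarded convolution.

To control it to the right of $s(I)$, extend $a$ and $\lambda$ as constants for $t>t_1$. Extend the sources $\cV_t\Psi$ and $F$ by zero, and $\Psi$ as a free wave. The preceding argument only used the free equation, and the $L^2_t$ norm of $\varpi$ is unchanged. So it applies on any longer interval, with $\cV\Phi$ still supported in $s(I)$. It shows that, to the right of $s(I)$, the second term differs by a negligible amount from $\la\lambda\tilde\Psi,h\ra$. The latter has $L^2_s$ norm $\les_h\|\Psi(t_1)\|_{L^2}$ there, by Lemmas~\ref{l:free} and \ref{l:loc}, which is also negligible. Thus $\la\hat\Phi,h\ra-\la\cV\hat\Phi,r_h\ra$ is negligible in $L^2_\tau$. This completes Step 2.

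\medskip
\textbf{Step 3: The high frequencies.}
By Step 2 and \eqref{sigma}, $\|[\Psi]\|_{L^2}$ and $\|\sigma\|_{L^2}$ are negligible. We use Lemma~\ref{l:ker}(i) for $|y|<R$, and Lemma~\ref{l:loc} with $\nu=\frac54$ for $|y|>R$, to get
\[
\|z^\circ\|_{L^2_tH^{1/2}_{3/2}}\les C_R\|\sigma\|_{L^2}+R^{-\frac14}(D+N).
\]
So this norm is negligible, and hence so is $\|\Xi^\circ\|_{L^2_tH^0_{3/2}}$. Moreover,
\begin{equation}\label{Sig}
\Sigma=\cV\Xi^\circ+\Sigma',\qquad\Sigma'=\cV(z^\circ+[\Psi])+(\sigma_1-\sigma)\chi,
\end{equation}
where $\Sigma'$ is negligible in $L^2_tH^{-1/2}_{-3/2}$. Since $\tilde\Psi=\Xi^\circ+z^\circ+[\Psi]$, Lemma~\ref{l:loc} reduces our task to showing that $\|L(\Xi)\|_{L^2_t}$ is negligible.

We begin with the mass identity for \eqref{Xi}. As $\Sigma$ has mean zero and $\cV$ is symmetric,
\[
\Im\la\Sigma,\tilde\Xi\ra=\Im\la\Sigma,\Xi^\circ\ra=\Im\la\Sigma',\Xi^\circ\ra .
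\]
It follows that $\|\Xi\|_{L^\infty L^2}$ is negligible.

Next, let $w_{k,e}$ be given by \eqref{arctan} with $r=r_k$, and set
\[
\Gamma=\sum_{k,e}P_k\Pi_e\gamma_{w_{k,e}}\Pi_eP_k .
\]
The $k$-th term of $\Gamma\Xi$ is bounded pointwise by $\Xi_k^*$. Hence $L(\Gamma\Xi)\les L(\Xi)$ and $\|\Gamma\Xi\|_S\les D+N$. We apply \eqref{mor} to $P_k\Xi$ and sum in $k$ and $e$, noting that $\mu=C\varpi^2$ for all $k$. This gives
\begin{equation}\label{morsum}
\|L(\Xi)\|_{L^2_t}^2\les\|\Xi\|_{L^\infty L^2}^2+D(D+N)+\int_I|\Im\la\Sigma,(\Gamma\Xi)^\circ\ra|\,dt .
\end{equation}
In the last integral, $\Sigma'$ contributes a negligible multiple of $D+N$. For the other part of \eqref{Sig}, we claim the fixed time bound
\begin{equation}\label{comm}
|\Im\la\cV\Xi^\circ,(\Gamma\Xi)^\circ\ra|\les\|\Xi^\circ\|_{H^0_{3/2}}L(\Xi).
\end{equation}
To prove it, split $\Gamma=\Gamma^{lo}+\Gamma^{hi}$ according to whether $2^k\lambda<1$ or $2^k\lambda\geq1$. For $\Gamma^{lo}$, we move $\cV$ to the other side and use the $H^1_{3/2}$ bound in Lemma~\ref{l:loc}.

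In the variable $y$, $\Gamma^{hi}$ is a symmetric scalar pseudodifferential operator which annihilates constants. Its symbol is bounded in $S^0_{1,0}$, uniformly in time. Thus $(\Gamma^{hi}\Xi)^\circ$ differs from $\Gamma^{hi}\Xi^\circ$ by a constant of size $O(\|\Xi^\circ\|_{H^0_{3/2}})$, and this constant contributes $O(\|\Xi^\circ\|_{H^0_{3/2}}^2)$. Finally,
\[
2|\Im\la\cV\Xi^\circ,\Gamma^{hi}\Xi^\circ\ra|=|\la(\Gamma^{hi}\cV-\cV\Gamma^{hi})\Xi^\circ,\Xi^\circ\ra|\les\|\Xi^\circ\|_{H^0_{3/2}}^2,
\]
because the commutator has symbol in $\la y\ra^{-3}S^0_{1,0}$. This proves \eqref{comm}.

By \eqref{morsum} and \eqref{comm}, $\|L(\Xi)\|_{L^2_t}$ is negligible. Therefore $N$ is negligible, and the theorem follows. \qed

\section{Bounds for the nonlinearity}\label{s:non}

We return to the Schr\"odinger map $u$ and to the operator $\cN$ in \eqref{N}.

\begin{proposition}\label{p:non}
Let $I\subset[0,T)$ be a compact interval on which $\cB\leq1$ and $\varepsilon_*:=\|\Psi_q\|_{Z^\sharp}\leq1$. Then
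\begin{equation}\label{non}
\|\varpi\|_{L^2}+\big\||\nabla u|\,|W|\big\|_{L^2}\les\varepsilon_*,\qquad\|\cN\Psi\|_{Z^*}\les(\eta+\varepsilon_*)\|\Psi\|_Z .
\end{equation}
If these hypotheses hold for all compact $I\subset[0,T)$, then $\|\cN\Psi_q\|_{Z^*([t,t'])}\to0$ as $t,t'\to T$.
\end{proposition}

\begin{proof}
The bound for $\varpi$ follows from \eqref{speed} and \eqref{Zloc}.

\medskip
\textbf{Step 1: The size of the coefficients.}
Define a dispersive and a localized envelope by
\begin{gather*}
\cR=|\psi^r|+\gf(\psi^r)+|W|+\gf(\cW),\\
\cL=\lambda^{-1}\la y\ra^{-2}+\gf(\psi^0)+\eta^{-1}\big(|\psi^\ell|+\gf(\psi^\ell)\big).
\end{gather*}
By \eqref{ell1}, $\|\cR\|_{L^4}\les\varepsilon_*$ and $\|\la y\ra^{3/2}\lambda\tilde\cL\|_{L^{10}_y}\les1$. Using $H^{1/2}\subset L^{5/2}$ and \eqref{Zloc}, we obtain
\begin{equation}\label{RL}
\|\cR v\|_{L^2}\les\varepsilon_*\|v\|_{L^4},\qquad\|\cL v\|_{L^2}\les\|\tilde v\|_{L^2_tH^{1/2}_{3/2}}\les\|v\|_Z .
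\end{equation}
Since $|\nabla u|\les\cR+\cL$, this completes the proof of the first inequality in \eqref{non}.

To estimate $\beta_x$, fix a time and assume that $g$ is the identity. Let $n^0=\kappa_\rho*Q$ and $n^1=\kappa_\rho*\bv$. The integrand of $\alpha_x[u]-\alpha_x[Q]$ is
\begin{equation}\label{three}
\omega_n(\partial_\rho n^1,\nabla n)+\omega_n(\partial_\rho n^0,\nabla n^1)+(\omega_n-\omega_{n^0})(\partial_\rho n^0,\nabla n^0).
\end{equation}
From \eqref{v} and the decay of $\nabla Q$ we have
\[
|n^1|\les\eta\,(1+|\log\rho|+\log\la y\ra),\qquad|\partial_\rho n^0|+|\nabla n^0|\les\frac{\log(2+\rho)}{(1+\rho+|y|)^2}.
\]
So the last term in \eqref{three} is $O(\eta\rho^{-2/5}(1+\rho+|y|)^{-3})$, and so is $\rho$ times its gradient. Also $|\alpha[Q]|\les\la y\ra^{-5/2}$. For the first two terms in \eqref{three} we use Cauchy--Schwarz in $\rho$ and \eqref{bernrho}. Together with \eqref{betac}, this gives
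\begin{equation}\label{betapt}
|\beta_x|\les\cR+\eta\cL .
\end{equation}

We also need a bound scale by scale. Let $\beta^j$ be the part of $\alpha_x[u]-\alpha_x[u^0]$ coming from $2^{-j-1}\leq\rho\leq2^{-j}$. We add $\beta^c_x$ to the term for which $1\leq2^j\lambda<2$, so that $\beta_x=\sum\beta^j$. Define
\[
G^r_j=\sum_{l}2^{-(l-j)_+}K_j*|P_l\psi^r|,\qquad G^s_j=\lambda^{-1}\rho_j^{-\frac15}(1+\rho_j+|y|)^{-\frac32},\qquad\rho_j=\frac1{2^j\lambda}.
\]
Let $k$ be one of the kernels $\kappa$, $x_i\kappa$, or a derivative of these, and let $\rho\approx2^{-j}$. Then $k_\rho*\psi^r$ is bounded both by $G^r_j$ and by $\cM\psi^r$. We replace $G_j^r$ by the minimum of these two functions. By H\"older's inequality and \eqref{ell1}, $|k_\rho*\psi^\ell|\les\eta G^s_j$ and $|k_\rho*\psi^0|\les G_j^s$. So \eqref{three} and \eqref{betac} give
\begin{equation}\label{betaj}
|\beta^j|+2^{-j}|\nabla\beta^j|\les2^{-j}(G^r_j+\eta G^s_j)(G^r_j+G^s_j).
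\end{equation}
By \eqref{ell2},
\begin{equation}\label{Gr}
\|G^r_j\|_X\les2^{\frac j2}c_j,\qquad\|c_j\|_{\ell^2}\les\varepsilon_* .
\end{equation}

\medskip
\textbf{Step 2: The potential.}
We have $b=\frac12(|\nabla u|^2-|W|^2)$ and $|\partial_ty|\leq\varpi\lambda^{-1}(1+|y|)$. Combining these with \eqref{alpha}, \eqref{betac} and \eqref{betapt} gives
\[
|U|\les(\cR+\eta\cL)(\cR+\cL)+\varpi\lambda^{-1}\la y\ra^{-\frac32}.
\]
The last term accounts for $\cA^0_t$ and $\alpha_t[u^0]$. Its contribution to $\int\la U\Psi,v\ra\,dt$ is at most
\[
\|\varpi\|_{L^2}\|\tilde\Psi\|_{L^2_tH^0_{3/2}}\|v\|_{L^\infty L^2}.
\]
The first term is estimated by \eqref{RL}. Hence $\|U\Psi\|_{Z^*}\les(\eta+\varepsilon_*)\|\Psi\|_Z$.

\medskip
\textbf{Step 3: The magnetic term.}
It remains to bound the time integral of $\sum_jM_j$, where
\[
M_j=\int\beta^j\cdot(\nabla\Psi\cdot\bar v-\Psi\cdot\nabla\bar v)\,dx .
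\]
We split $\Psi$ and $v$ into $P_{\leq j}$ and the pieces $P_k$ with $k>j$. In each resulting term with a factor of frequency above $2^j$, we integrate by parts to move the derivative away from the factor of higher frequency. Set
\[
v^\flat_j=\sum_k2^{-(j-k)_+}v_k^*,\qquad v^{\rm av}_j=K_j*|v| .
\]
The function $v_j^\flat$ bounds $P_{>j}v$ and $2^{-j}\nabla P_{\leq j}v$. The function $v_j^{\rm av}$ bounds $P_{\leq j}v$ and $2^{-j}\nabla P_{\leq j}v$. By \eqref{betaj}, $|M_j|$ is bounded by the integral in $x$ of
\begin{equation}\label{Mj}
(G^r_j+\eta G^s_j)(G^r_j+G^s_j)\Big(\sum_{k,k'>j}2^{\min(k,k')-j}\Psi_k^*v_{k'}^*+\Psi_j^\flat v_j^{\rm av}+\Psi_j^{\rm av}v_j^\flat\Big).
\end{equation}

\emph{a) The double sum.} We write
\[
2^{\min(k,k')-j}=2^{-\frac{|k-k'|}2}\,2^{\frac{k-j}2}\,2^{\frac{k'-j}2}.
\]
By Cauchy--Schwarz, it then suffices to know that
\begin{equation}\label{hh}
\sum_{j<k}2^{k-j}\|G^r_jv_k^*\|_{L^2}^2\les\varepsilon_*^2\|v\|_S^2,\qquad\sum_{j<k}2^{k-j}\|G^s_jv_k^*\|_{L^2}^2\les\|v\|_S^2 .
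\end{equation}
The first bound follows from \eqref{ck} and \eqref{Gr}. The second follows from \eqref{ck} and the pointwise inequality
\[
\sum_{j<k}2^{k-j}(G^s_j)^2\les2^kr_k(r_k+|x-a|)^{-2}.
\]

\emph{b) The other two terms.} They are symmetric, so we only consider $\Psi_j^\flat v_j^{\rm av}$. By \eqref{ck} and \eqref{Gr},
\begin{equation}\label{rr}
\sum_j\|G^r_j\Psi_j^\flat\|_{L^2}\les\sum_{j,k}2^{-\frac{|j-k|}2}c_j\,c_k(\Psi)\les\varepsilon_*\|\Psi\|_S .
\end{equation}
Also $G^r_jv_j^{\rm av}\les\cM\psi^r\,\cM v$, and this function has $L^2_{t,x}$ norm $\les\varepsilon_*\|v\|_S$. This settles the term with $(G^r_j)^2$.

In the remaining terms we attach a factor $G^s_j$ to $\Psi_j^\flat$. At each time we have
\begin{equation}\label{ss}
\|G^s_j\Psi_j^\flat\|_{L^2_x}\les\min\big(\rho_j^{\frac3{10}},\rho_j^{-\frac12}\big)L(\Psi),\qquad\|G^s_jv_j^{\rm av}\|_{L^2_x}\les\rho_j^{-\frac15}\|\tilde v\|_{H^0_{3/2}} .
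\end{equation}
The second bound holds because $G_j^s$ varies slowly at scale $2^{-j}$. For the first, take $\lambda=1$ and $a=0$, so that $\rho_j=2^{-j}$, and consider two cases.

If $j\geq0$, then $\|\la y\ra^{-3/2}\Psi_k^*\|_{L^2}\les2^{-k_+/2}L_k$, where for $k<0$ we use \eqref{lowk}. Summing in $k$ gives $\|\la y\ra^{-3/2}\Psi_j^\flat\|_{L^2}\les\rho_j^{1/2}L$.

If $j<0$, then $\|(\rho_j+|y|)^{-3/2}\Psi_k^*\|_{L^2}\les\rho_j^{-1/2}2^{-k_+/2}L_k$ for all $k$. For $k\geq j$ this follows from the definition of $L_k$, and for $k<j$ from \eqref{lowk}. Summing in $k$ loses at most a factor $1+\log\rho_j$, which is absorbed by $\rho_j^{-1/5}$. This proves \eqref{ss}.

Now
\[
\sum_j\min\big(\rho_j^{\frac3{10}},\rho_j^{-\frac12}\big)\big(1+\rho_j^{-\frac15}\big)\les1 .
\]
So at each time the remaining terms add up to at most a constant times
\[
L(\Psi)\big(\|\cM\psi^r\,\cM v\|_{L^2_x}+\eta\|\tilde v\|_{H^0_{3/2}}\big).
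\]
Integrating in time completes the proof of \eqref{non}.

\medskip
\textbf{Step 4: The tail.}
In each term above, $\Psi$ enters through one of the following quantities: the $L^4$ norm of $\Psi$, the $L^2_t$ norm of $L(\Psi)$ or of $\|\tilde\Psi\|_{H^{1/2}_{3/2}}$, or one of the sums on the left of \eqref{hh} and \eqref{rr}. For $\Psi=\Psi_q$, all of these are finite on $[0,T)$. By dominated convergence, their restrictions to $[t,T)$ tend to zero as $t\to T$. This proves the last assertion.
\end{proof}

\section{The final bootstrap}\label{s:final}

We now prove Theorem~\ref{t:all}. Theorem~\ref{t:one} is the special case $Q=Q^1$, in which \eqref{close} holds with $\eta=C\delta$ by \eqref{rigid} and the conservation of energy.

\subsection{The dispersive bounds}
On $I=[0,t_1]$ consider
\[
\mathcal F(t_1)=\|\cN\Psi_q\|_{Z^*}+\|\varpi\|_{L^2}.
\]
The coefficients of $\cN$ are bounded on compact time intervals, so $\cN\Psi_q\in L^1_{loc}L^2$. Hence $\mathcal F$ is continuous, and $\mathcal F(0+)=0$.

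Suppose that $\mathcal F(t_1)\leq\varepsilon_0$, where $\varepsilon_0$ is a small constant depending only on $Q$, and that $\eta_0\ll\varepsilon_0$. Then $\cB\leq\cB_0$ by \eqref{speed}. Theorem~\ref{t:lin} gives
\[
\varepsilon_*=\|\Psi_q\|_{Z^\sharp}\les\delta+\|\cN\Psi_q\|_{Z^*}\les\varepsilon_0 .
\]
By Proposition~\ref{p:non}, $\varepsilon_*\les\delta+(\eta+\varepsilon_*)\varepsilon_*$. Therefore $\varepsilon_*\les\delta$ and $\mathcal F(t_1)\les\delta\ll\varepsilon_0$. By continuity we conclude that
\begin{equation}\label{global}
\sup_{t_1<T}\|\Psi_q\|_{Z^\sharp([0,t_1])}\les\delta .
\end{equation}
Together with \eqref{non}, this proves \eqref{main}.

\subsection{The continuation criterion}
Let $\phi\in C(I;H^1)$ solve $(iD_t+D_jD_j-b)\phi=f\in L^1L^2$ on a compact interval $I\subset[0,T)$. We apply Theorem~\ref{t:lin} to \eqref{Psi}, and absorb $\cN\Psi$ using \eqref{non} and \eqref{global}. This gives the covariant Strichartz estimate
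\begin{equation}\label{str}
\|\phi\|_{L^\infty L^2\cap L^4}\les\|\phi(t_0)\|_{L^2}+\|f\|_{L^{4/3}} .
\end{equation}

From now on $[0,T)$ is the maximal interval of existence. Suppose that $T<\infty$. By \eqref{main}, $a(t)$ and $\lambda(t)$ have limits as $t\to T$. We claim that $\lambda(T-)=0$.

If not, then $\lambda$ is bounded below. By \eqref{ell1} we have $\|\nabla u\|_{L^4_x}\les\lambda^{-1/2}+\|W\|_{L^4_x}$, so $\psi=(\psi_1,\psi_2)$ belongs to $L^4([0,T)\times\R^2)$. We apply spatial covariant derivatives to $\psi_t=iD_j\psi_j$ and commute them using $dA=-u^*\omega$. For each $n\geq1$ this gives
\[
|(iD_t+D_jD_j-b)D^n\psi|\les_n\sum_{n_1+n_2+n_3=n}|D^{n_1}\psi|\,|D^{n_2}\psi|\,|D^{n_3}\psi| .
\]
Integration by parts gives the covariant interpolation inequality
\[
\|D^l\psi\|_{L^4}\les_n\|\psi\|_{L^4}^{1-l/n}\|D^n\psi\|_{L^4}^{l/n},\qquad0\leq l\leq n .
\]
So \eqref{str} yields, on $[t_0,t_1]\subset[0,T)$,
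\[
\|D^n\psi\|_{L^\infty L^2\cap L^4}\les_n\|D^n\psi(t_0)\|_{L^2}+\|\psi\|_{L^4}^2\|D^n\psi\|_{L^4}.
\]
For $t_0$ close to $T$ the last term can be absorbed. Thus all the covariant Sobolev norms of $\nabla u$ stay bounded as $t\to T$, and hence so do the usual ones \cite{DW}. This contradicts the maximality of $T$, and proves the claim. Cauchy--Schwarz now gives
\[
\lambda(t)\leq\sqrt{T-t}\;\|\lambda'\|_{L^2(t,T)}=o(\sqrt{T-t}).
\]
If $T=\infty$, then $\varpi\in L^2$ similarly gives $|a|+\lambda=o(\sqrt t)$.

\subsection{The asymptotics of the reduced field}
Whether $T$ is finite or not, there is $\Psi_+\in L^2$ such that
\begin{equation}\label{scat}
\lim_{t\to T}\|\Psi_q(t)-e^{it\Delta}\Psi_+\|_{L^2}=0 .
\end{equation}
Indeed, $\sum_k\|P_k\Psi_q\|_{L^\infty L^2}^2<\infty$ by \eqref{global}, so it suffices to consider one dyadic piece. If $\|f\|_{L^2}=1$, then $v=e^{it\Delta}P_kf$ satisfies $\|v\|_Z\les1$ by Lemmas~\ref{l:free} and \ref{l:loc}. Pairing \eqref{Psi} with $v$ gives
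\[
\big\|P_k\big(e^{-it'\Delta}\Psi_q(t')-e^{-it\Delta}\Psi_q(t)\big)\big\|_{L^2}\les\|\tilde\Psi_q\|_{L^2([t,t'];H^{1/2}_{3/2})}+\|\cN\Psi_q\|_{Z^*([t,t'])} .
\]
The right side tends to zero as $t,t'\to T$, by \eqref{global} and Proposition~\ref{p:non}. This proves \eqref{scat}.

It follows that, for every $R$,
\begin{equation}\label{locdec}
\lim_{t\to T}\|W(t)\|_{L^2(|x-a|\leq R\lambda)}=0 .
\end{equation}
For $T<\infty$ this holds because $\lambda\to0$. For $T=\infty$, we approximate $\Psi_+$ by a Schwartz function, and use the dispersive decay together with $\lambda=o(t)$.

\subsection{The bubble}
Let $\cQ$ be the set of maps $Q'$ such that $W[Q']=0$ and $\bv=Q'-Q$ satisfies \eqref{v}. These are harmonic maps of degree $m$. Viewed as maps on $\S^2$, they have small energy on all discs of a fixed radius. By $\varepsilon$-regularity, $\cQ$ is therefore compact in $C^\infty(\S^2)$. If $m=1$, then $\cQ=\{Q\}$ by the uniqueness in Lemma~\ref{l:mod}.

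By \eqref{locdec}, every weak limit of $O^{-1}\tilde u(t)$ as $t\to T$ belongs to $\cQ$. Let $Q(t)$ be an element of $\cQ$ which is closest to $O^{-1}\tilde u(t)$ in $H^0_2$, and redefine $\bv=O^{-1}\tilde u-Q(t)$. By Rellich's theorem,
\begin{equation}\label{weak}
\|\bv\|_{H^0_2}\to0,\qquad\nabla\bv\rightharpoonup0\quad\text{in }L^2_y,\qquad\text{as }t\to T .
\end{equation}
Expanding the energy of $Q(t)+\bv$ and using the compactness of $\cQ$, we get
\begin{equation}\label{dec}
\lim_{t\to T}\tfrac12\|\nabla\bv\|_{L^2}^2=\delta^2 .
\end{equation}

\subsection{The case of finite time blow-up}
By \eqref{ut}, $u(t)$ converges in the sense of distributions as $t\to T$. Its limit $u^*$ is a finite energy map into $\S^2$. The convergence is strong in $L^2_{loc}$, and $\nabla u(t)\rightharpoonup\nabla u^*$. In particular $W(t)\rightharpoonup W[u^*]$.

This last convergence is in fact strong. Indeed, $\Psi_q(t)$ converges in $L^2$ by \eqref{scat}. By \eqref{E}, any sequence of times has a subsequence along which $\cE$ converges boundedly almost everywhere. Along this subsequence, $W=\Re(\cE\Psi_q)$ converges in $L^2$. Hence $\frac12\|W[u^*]\|_{L^2}^2=\delta^2$.

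Since $\lambda\to0$, we have $\nabla(u-(Q(t))_g)\rightharpoonup\nabla u^*$. By \eqref{dec}, $E(u^*)\leq\delta^2<4\pi$. So $u^*$ has degree zero, and \eqref{bog} gives $E(u^*)=\delta^2$. Comparing with \eqref{dec}, we see that the weak convergence is strong. This proves (a).

\subsection{The case of global solutions}
The first component of $\Psi_q$ is supported in $|y|\leq2$, so it tends to zero by \eqref{locdec}. Thus $\Psi_+=(0,q_+)$. Define $f_+\in\dot H^1$ by $(\partial_1+i\partial_2)f_+=q_+$, so that $\|\nabla f_+\|_{L^2}^2=2\delta^2$. Write the second column of $\cE$ as $\mathbf e=\mathbf e_1-i\mathbf e_2$. By \eqref{E} and the definition of $\zeta$, these fields have the properties stated in (b).

Let $f=e^{it\Delta}f_+$. By \eqref{E} and \eqref{scat},
\begin{equation}\label{Wasy}
\cW=\Re(\mathbf e\,\nabla f)+\Re\big(i\mathbf e\,(\partial_2f,-\partial_1f)\big)+o_{L^2}(1).
\end{equation}
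The identity \eqref{vid} remains valid with $Q(t)$ in place of $Q$, and with the new $\bv$. By the last form of $J$ in \eqref{J}, and by \eqref{weak},
\[
\|\cT\nabla Q(t)\|_{L^2}\les\|\bv\|_{H^0_2}\to0 .
\]
In the original variables we thus have
\[
\nabla\big(u-(Q(t))_g\big)=(1-\cT)^{-1}\nabla\Delta^{-1}\dv\cW+o_{L^2}(1).
\]
The operators in this formula are uniformly bounded on $L^2$. So, in evaluating them on the leading part of \eqref{Wasy}, we may assume by density that $f_+$ is a Schwartz function.

Set $F=\Re(\mathbf e f)$ and $F'=\Re(i\mathbf ef)$. Since $\|f\|_{L^\infty}\to0$ and $\nabla\mathbf e$ is bounded in $L^2$, the leading part of \eqref{Wasy} equals
\[
\nabla F+(\partial_2F',-\partial_1F')+o_{L^2}(1).
\]
The operator $\nabla\Delta^{-1}\dv$ preserves the first term and annihilates the second. By the second form of $J$ in \eqref{J}, we have $\|\cT\nabla F\|_{L^2}\les\|F\|_{L^\infty}\to0$. We conclude that
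\[
\nabla\big(u-(Q(t))_g\big)=\Re(\mathbf e\,\nabla f)+o_{L^2}(1).
\]
This is \eqref{res-b}, and the proof of Theorem~\ref{t:all} is complete. \qed

\end{document}
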